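\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\med}{\operatorname{median}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Arctic curves with a random $q$]{The arctic curve for paths with a random $q$ on every square: two thresholds and a universal limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n$ non-intersecting lattice paths with arbitrary starting points, weighted by their area. The parameter $q$ is drawn independently on each unit square, with $\log q$ fluctuating by an amount $\lambda$. We find two different thresholds. For $\lambda\ll(\log n)^{-3/4}$ the outermost path follows the arctic curve of the pure model, while for $\lambda\gg(\log n)^{-3/4}$ no macroscopic frozen region survives unless the boundary forces it. The limit shape is unchanged as long as $\lambda\ll(\log n)^{-1/2}$. For $\lambda\gg(\log n)^{-1/2}$, in particular for every fixed $\lambda>0$, it is replaced by a new deterministic shape, which depends neither on the mean of $\log q$ nor on the law or strength of the disorder. Its surface tension solves a singular Monge--Amp\`ere equation. This shape has no unforced facets, although almost no microscopic window contains all three types of lozenges.
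\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Large families of non-intersecting lattice paths, or equivalently large lozenge tilings, separate into frozen and liquid phases along an \emph{arctic curve} \cite{JPS}. For uniform weights, and for weights $q^{\rm area}$ with $q$ close to $1$, this is explained by a variational principle. The height function has a deterministic limit shape, and the frozen regions are its facets \cite{CKP,KO}.

The \emph{tangent method} of Colomo and Sportiello \cite{CS} reaches the same curve by another route, which looks only at the outermost path. It has been justified in several homogeneous models, beginning with \cite{Agg}. Di Francesco and Guitter \cite{DFG} used it to compute the arctic curve of $q$-weighted paths with arbitrary starting points, and ended by asking what can be done for position-dependent weights.

We address this question for generic weights, by giving each unit square its own independent random $q$. These are the face weights of the underlying dimer model, that is, its gauge-invariant parameters. We determine when the arctic curve survives, when the outermost path stops detecting it, and what replaces the limit shape.

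\medskip

Fix integers $0=a_1<\dots<a_n$. The $i$-th path goes from $(a_i,0)$ to $(0,i-1)$ by west and north unit steps, and distinct paths share no vertex. For a unit square $v$, let $H(v)$ be the number of paths to its southwest, so that $v$ lies under $n-H(v)$ paths. A configuration has weight
\begin{equation}\label{eq:weight}
\prod_v q_v^{\,n-H(v)},\qquad q_v=\qq^{1/n}\,e^{-\lambda_n\omega_v},
\end{equation}
where $v$ runs over the squares of $[0,a_n]\times[0,n-1]$. Here $\qq=e^b>0$ is fixed and $\lambda_n\ge0$. The $\omega_v$ are independent and identically distributed, sub-Gaussian, with mean $0$ and variance $1$. We write $Z_n$ for the partition function. The case $\lambda_n=0$, which we call \emph{pure}, is the model of \cite{DFG}.

We assume that $a_n/n\to A>1$, and that $n^{-1}\#\{i:a_i<nx\}$ converges to a function $\mu(x)$ with $0<\mu<1$ on $]0,A[$. Gaps and fully filled intervals are allowed, so the hexagon is included. The rescaled height function $h_n=n^{-1}H(n\,\cdot)$ is defined on $D=[0,A+1]\times[0,1]$ and has its gradient in the triangle
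\[
\Delta=\{p\in\R^2:\ p_1\ge0,\ p_2\ge0,\ p_1+p_2\le1\},
\]
whose vertices correspond to the three types of lozenges. Its possible limits form the set $\cA$ of Lipschitz functions $g$ on $D$ with $\nabla g\in\Delta$ and $h^-\le g\le h^+$, where
\begin{equation}\label{eq:hpm}
h^-(x,y)=\max\big(y,\mu(x)\big),\qquad h^+(x,y)=\min\big(1,\,y+\mu(x-y)\big).
\end{equation}
Outside the open set $D^\circ=\{h^-<h^+\}$, the height is forced by the boundary.

Let $h_0\in\cA$ be the limit shape of the pure model. Let $\Gamma$ be the lower left boundary of its empty region $\{h_0=1\}$ in $[0,A]\times[0,1]$. This curve joins $(A,0)$ to $(0,1)$ and contains the ``right part'' of the arctic curve computed in \cite{DFG}. We do not use the formula for it. Below, probabilities refer to the joint law of the disorder and the paths, and ``whp'' means with probability tending to $1$.

Our first result concerns the frozen regions.

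\begin{thm}\label{thm:arctic}
{\rm(a)} If $\lambda_n(\log n)^{3/4}\to0$, the rescaled outermost path converges in probability to $\Gamma$.

{\rm(b)} If $\lambda_n(\log n)^{3/4}\to\infty$, then for every non-empty open set $U\subset D^\circ$, whp the region $nU$ contains more than one type of lozenge. In particular, the rescaled outermost path converges in probability to the union of the top and right sides of $[0,A]\times[0,1]$.
\end{thm}

The limit shape has a different threshold. Let $\Phi$ be the concave function on $\Delta$, positive inside, which solves
\begin{equation}\label{eq:MA}
\det D^2\Phi=\frac1{(2\pi\Phi)^2}\ \text{ in }\inter\Delta,\qquad \Phi=0\ \text{ on }\partial\Delta ,
\end{equation}
and put $I(g)=\int_D\Phi(\nabla g)$. For comparison, the entropy of the pure model solves the same boundary problem with the constant right-hand side $\pi^2$ \cite{KO}.

\begin{thm}\label{thm:shape}
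Let $s_n=\lambda_n(\log n)^{1/2}$.

{\rm(a)} If $s_n\to0$, then $h_n\to h_0$ uniformly, in probability.

{\rm(b)} The functional $I$ has a unique maximizer $h_\infty$ in $\cA$, and $\nabla h_\infty\in\inter\Delta$ almost everywhere in $D^\circ$. If $s_n\to\infty$, then in probability
\[
\|h_n-h_\infty\|_\infty\to0,\qquad \frac{\log Z_n}{s_n\,n^2}\to I(h_\infty).
\]

{\rm(c)} Fix $r\ge1$ and partition the lattice into $r\times r$ windows. If $s_n\to\infty$, the proportion of windows containing all three types of lozenges tends to $0$ in probability.
\end{thm}

Thus any fixed amount of disorder destroys the arctic curve. The new shape $h_\infty$ is not random and depends only on $\mu$. All three lozenges have positive density in every macroscopic part of $D^\circ$, yet they almost never occur close together.

The two theorems also isolate the window
\[
(\log n)^{-3/4}\ll\lambda_n\ll(\log n)^{-1/2},
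\]
in which the two routes to the arctic curve disagree. The limit shape and its facets are those of the pure model, but the outermost path runs into the corner of the domain. The basic assumption of the tangent method therefore fails there, although the model is determinantal and all $q_v$ tend to $1$.

\medskip

The recent work on disordered tilings that we know of takes the \emph{edge} weights to be random \cite{BPZ,DVP}. Independent edge weights change the free energy by $O(n^2)$, the order of the entropy. Independent face weights act instead as a random field on the height, in the critical dimension of Imry and Ma \cite{IM}. Fluctuations and Gibbs states of real-valued surfaces in a random field were studied in \cite{vEK,DHP}.

Our two exponents come from planar matching. The power $1/2$ is due to Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. The power $3/4$ is due to Leighton and Shor \cite{LS}, and it also governs the random field Ising model \cite{DW} and curves in white noise \cite{COP}. The work closest to Section~\ref{sec:strong} is that of Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}, who determine the asymptotic matching cost on the torus; see also \cite{HWWM} for the square. They treat the logarithm of the scale as the time of a controlled martingale and obtain a parabolic Monge--Amp\`ere equation. Section~\ref{sec:strong} uses the same mechanism, and $\sqrt t\,\Phi$ is a self-similar solution of such an equation, written in the slope variable. A limit shape theorem needs the optimal energy near \emph{each} macroscopic profile, with prescribed boundary values, and we prove this from scratch. Theorem~\ref{thm:arctic} rests on different ideas, namely two surgeries which remove or insert a single path.

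\medskip

The paper is organized as follows. Section~\ref{sec:height} describes the height function and collects the estimates on the random field. Section~\ref{sec:tension} studies $\Phi$ and the associated variational problem. Section~\ref{sec:strong} completes the proof of Theorem~\ref{thm:shape}. The two parts of Theorem~\ref{thm:arctic} are proved in Sections~\ref{sec:persist} and~\ref{sec:melt}. Section~\ref{sec:conclusion} discusses what remains open.

\section{Height functions and the random field}\label{sec:height}

\subsection{Height functions}

Label each square by its upper right corner, and extend $H$ to a boundary layer by
\[
H(x,0)=\#\{i:a_i<x\},\qquad H(0,y)=y,\qquad H(x,y)=n\ \text{ if $y=n$ or $x>a_n$}.
\]
Configurations are then in bijection with the integer functions having these boundary values whose increments along $(1,0)$, $(0,1)$ and $(1,1)$ lie in $\{0,1\}$. We interpolate $H$ linearly on the triangulation with these three edge directions. On each triangle $\nabla H$ is a vertex of $\Delta$, which is the type of the lozenge covering it.

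Let $R(u)=\max(0,u_1,u_2)$ be the support function of $\Delta$. On a convex set, $\nabla g\in\Delta$ is equivalent to
\begin{equation}\label{eq:lip}
g(x)-g(x')\le R(x-x')\quad\text{for all }x,x'.
\end{equation}
A function satisfying \eqref{eq:lip} on a set $S$ extends to the plane by $\inf_{x'\in S}\{g(x')+R(x-x')\}$. Maxima, minima and medians preserve \eqref{eq:lip}.

Define $h_n^\pm$ and $\cA_n$ as $h^\pm$ and $\cA$, with $\mu$ replaced by $\mu_n=h_n(\cdot,0)$. Then $h_n\in\cA_n$, and $h_n^\pm\to h^\pm$ uniformly. Each $g\in\cA$ is the uniform limit of $\med(h_n^-,g,h_n^+)\in\cA_n$. In the same way, $\cA_n$ lies within distance $o(1)$ of the compact set $\cA$.

For the pure model we use only the variational principle \cite{CKP,KO,Gor}, in the following form. For every $\eps>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{eq:CKP}
{\rm Prob}_{\lambda_n=0}\big(\|h_n-h_0\|_\infty>\eps\big)\le e^{-cn^2}.
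\end{equation}

\subsection{Sums of the field}

For a finite set $V\subset\Z^2$, write $\omega(V)=\sum_{v\in V}\omega_v$, and let $|\partial V|$ be the number of edges of $\Z^2$ leaving $V$.

\begin{lemma}\label{lem:flow}
Let $(\eta_v)$ be independent and centered, with variance $\sigma^2$, on a box with sides $O(m)$. There are random numbers $J_e$, indexed by the edges, such that
\[
\sum_v\eta_v\varphi(v)=\sum_eJ_e\nabla\varphi(e)
\]
for every $\varphi$ vanishing on the boundary of the box, and $\E\sum_e|J_e|\le C\sigma m^2\sqrt{\log m}$.
\end{lemma}

\begin{proof}
Let $J$ be the gradient of the solution of the discrete Dirichlet problem with source $\eta$. Then $\E\sum J_e^2$ is $\sigma^2$ times the trace of the Green function, which is $O(m^2\log m)$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}{\rm(a)}]
By Lemma~\ref{lem:flow}, $\lambda_n\sum_v\omega_v(H-H')(v)$ is $O(s_nn^2)$ in probability, uniformly over pairs of configurations. So whp the density of the disordered measure with respect to the pure one is at most $e^{o(n^2)}$, and \eqref{eq:CKP} applies.
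\end{proof}

We shall also use the Leighton--Shor bound
\begin{equation}\label{eq:LS}
\E\max_{\emptyset\ne V\subset[-Cn,Cn]^2}\frac{|\omega(V)|}{|\partial V|}=O\big((\log n)^{3/4}\big).
\end{equation}
For Gaussian $\omega$ and connected $V$ this is proved in \cite[Section 2]{DW}, following \cite{LS,Tal}. A general $V$ is split into its components. The sub-Gaussian case follows from Talagrand's comparison theorem \cite{Tal}, which bounds the expected supremum of linear forms in independent centered sub-Gaussian variables by a constant times its Gaussian counterpart.

\subsection{Comparison with white noise}

Embed $D$ in a torus $\T=\R^2/(\Lambda\Z)^2$, with $\Lambda>A+2$ an integer. Let $\xi=\Lambda^{-1}\sum_k\xi_ke^{ik\cdot x}$ be a real white noise on $\T$, and let $\Pi$ project on the modes $1\le|k|<n$. For $\varphi$ vanishing outside $D$, put
\[
W_n(\varphi)=\frac1{n\sqrt{\log n}}\sum_v\omega_v\,\varphi(v/n),\qquad X_n(\varphi)=\frac{\xi(\Pi\varphi)}{\sqrt{\log n}} .
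\]

\begin{lemma}\label{lem:white}
For each $n$, one can couple $\omega$ and $\xi$ so that $\E\sup|W_n(\varphi)-X_n(\varphi)|\to0$. The supremum is over $2$-Lipschitz functions vanishing outside $D$.
\end{lemma}

\begin{proof}
Group the sites into $r\times r$ blocks $B$. After rescaling, $B$ is a square of side $r/n$ with a corner $x_B$. Couple the variables $S_B=\omega(B)/r$, independently over blocks, with standard Gaussians $\zeta_B$. By the central limit theorem we can arrange that $\E(S_B-\zeta_B)^2=\eps_r^2$, with $\eps_r\to0$ as $r\to\infty$. Choose $\xi$ with $\xi(1_B)=(r/n)\zeta_B$, and let $\bar\varphi=\sum_B\varphi(x_B)1_B$.

We estimate three errors, in expectation and uniformly in $\varphi$.
\begin{itemize}
\item Replacing $n^{-1}\sum\omega_v\varphi(v/n)$ by $(r/n)\sum S_B\varphi(x_B)$ costs $O(r)$.
\item Replacing $S_B$ by $\zeta_B$ costs $O(\eps_r\sqrt{\log n})$, by Lemma~\ref{lem:flow}. The result is $\xi(\bar\varphi)$.
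\item The modes $|k|<1$ of $\varphi$ contribute $O(1)$. Apart from these, $\bar\varphi-\Pi\varphi$ has $L^2$ norm $O(r/n)$ and lies in a fixed space of dimension $O(n^2)$. So replacing $\bar\varphi$ by $\Pi\varphi$ costs $O(r)$.
\end{itemize}
It remains to let $r$ grow slowly with $n$.
\end{proof}

\section{The surface tension at strong disorder}\label{sec:tension}

\subsection{Behavior at the boundary of the triangle}

On a bounded convex domain and for any $\beta>0$, the problem $\det D^2u=|u|^{-\beta}$ with zero boundary values has a unique convex solution, smooth inside and continuous up to the boundary \cite{CY,Le}. Taking $\beta=2$ and multiplying by a negative constant gives $\Phi$. Note that $D^2\Phi$ is negative definite in $\inter\Delta$.

The pure entropy has finite slope at the vertices of $\Delta$, which is what allows facets. For $\Phi$ this fails.

\begin{lemma}\label{lem:slope}
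If $p\in\partial\Delta$ and $p'\in\inter\Delta$, then $\eps^{-1}\Phi\big(p+\eps(p'-p)\big)\uparrow\infty$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
The ratio is monotone by concavity. Suppose that it is bounded. For some $c>0$, the disc of radius $2c\eps$ about $p+\eps(p'-p)$ lies in $\Delta$. As $\Phi$ is concave and non-negative, it is $O(\eps)$ on this disc. Hence $|\nabla\Phi|\le C$ on the concentric disc $B_\eps$ of radius $c\eps$. By \eqref{eq:MA}, the area of $\nabla\Phi(B_\eps)$ is bounded below, independently of $\eps$. Infinitely many of the $B_\eps$ are pairwise disjoint, and $\nabla\Phi$ is injective. Their images cannot all fit in a bounded set.
\end{proof}

\subsection{The variational problem}

\begin{prop}\label{prop:var}
The functional $I$ has a unique maximizer $h_\infty$ in $\cA$, and $\nabla h_\infty\in\inter\Delta$ almost everywhere in $D^\circ$.
\end{prop}

\begin{proof}
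A maximizer exists because $I$ is concave and upper semicontinuous on the compact set $\cA$.

Each point of $D^\circ$ has a neighborhood on which some element of $\cA$ has gradient $(1/3,1/3)$: take the median of $h^-$, $h^+$ and a suitable affine function. A countable convex combination of such elements gives $g^*\in\cA$ with $\nabla g^*\in\inter\Delta$ almost everywhere in $D^\circ$.

Let $g$ be a maximizer. The quotients
\[
\eps^{-1}\big[\Phi\big((1-\eps)\nabla g+\eps\nabla g^*\big)-\Phi(\nabla g)\big]
\]
are bounded below, increase as $\eps\downarrow0$, and have non-positive integrals. By Lemma~\ref{lem:slope} they tend to $+\infty$ almost everywhere on $D^\circ\cap\{\nabla g\in\partial\Delta\}$. This set is therefore null. Since $\Phi$ is strictly concave in $\inter\Delta$, two maximizers have the same gradient almost everywhere in $D^\circ$. They coincide outside $D^\circ$, so they are equal.
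\end{proof}

\section{The limit shape at strong disorder}\label{sec:strong}

For $h\in\cA_n$ we put $\cX(h)=X_n(h-h_n^-)$. We will show that the maximum of $\cX$ near a profile $g$ is asymptotically at most $I(g)$, and that the global maximum reaches $\max I$.

\subsection{Decomposition into scales}

Fix an integer $K$ and divide the frequencies into shells
\[
S_j=\{k:\ \rho_{j-1}\le|k|<\rho_j\},\qquad \rho_j=n^{j/K},\qquad 1\le j\le K .
\]
We always let $n\to\infty$ first and $K\to\infty$ afterwards. A \emph{field of order $d$} on the $j$-th shell is a real scalar or vector field
\[
f_j(x;y)=\frac1{\Lambda\sqrt{\log n}}\sum_{k\in S_j}m_j(k;y)\,\xi_k\,e^{ik\cdot x}.
\]
Here $m_j$ is homogeneous of degree $-d$ in $k$ and smooth in a parameter $y\in\R^2$, and $m_j$, $\partial_ym_j$ are uniformly bounded for $|k|=1$. Distinct shells are independent. The variance of $f_j(x;y)$ is
\begin{equation}\label{eq:var}
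O(\rho_j^2/\log n)\ \text{ if }d=0,\qquad O(1/K)\ \text{ if }d=1,\qquad O(\rho_{j-1}^{-2}/\log n)\ \text{ if }d=2 .
\end{equation}

\begin{lemma}\label{lem:chain}
Let $Y_0:\T\to\R^2$ be smooth and deterministic. Let $f_j$ be vector fields of order $1$ and $\tilde f_j$ scalar fields of order $2$. Define
\[
Y_j(x)=Y_{j-1}(x)+f_j\big(x;Y_{j-1}(x)\big),\qquad \psi(x)=\sum_{j=1}^K\tilde f_j\big(x;Y_{j-1}(x)\big).
\]
For each $x$, the sequence $Y_j(x)$ is a martingale with conditionally Gaussian increments. For fixed $K$, uniformly in $x$,
\[
\E|\nabla Y_K|^2=O\Big(\frac{n^2}{\log n}\Big),\qquad
\E\psi^2+\E\Big|\nabla\psi-\sum_j(\nabla_x\tilde f_j)(x;Y_{j-1})\Big|^2=O\Big(\frac1{\log n}\Big).
\]
\end{lemma}

\begin{proof}
Both $Y_{j-1}$ and $\nabla Y_{j-1}$ depend only on the first $j-1$ shells. Condition on these. The chain rule and \eqref{eq:var} give $\E|\nabla Y_j|^2\le C\,\E|\nabla Y_{j-1}|^2+C\rho_j^2/\log n$, hence $\E|\nabla Y_j|^2=O(1+\rho_j^2/\log n)$. The error in $\nabla\psi$ is the sum of the terms $\partial_y\tilde f_j\,\nabla Y_{j-1}$. Each has second moment $O(\rho_{j-1}^{-2}/\log n)\,\E|\nabla Y_{j-1}|^2=O(1/\log n)$. The bound on $\psi$ is immediate from \eqref{eq:var}.
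\end{proof}

For a positive definite matrix $M$, let $u_j(x;M)$ be the field with symbol $1/(k\cdot Mk)$. The vector field $\cE=\sum_j\nabla u_j(\cdot\,;\Id)$ has bounded variance, and
\[
X_n(\varphi)=\int\cE\cdot\nabla\varphi .
\]
The difference $M\nabla u_j(\cdot\,;M)-\nabla u_j(\cdot\,;\Id)$ is divergence free. It therefore equals $\nabla^\perp w_j(\cdot\,;M)$ for a field $w_j$ of order $2$.

Finally, the two expectations below are both equal to $(\Lambda^2\log n)^{-1}\sum_{S_j}(k\cdot Mk)^{-1}$. Integrating in polar coordinates gives
\begin{equation}\label{eq:kappa}
\E\big[\nabla u_j(M)\cdot M\nabla u_j(M)\big]=\E\big[\nabla u_j(\Id)\cdot\nabla u_j(M)\big]\longrightarrow\frac{\kappa(M)}K,\qquad \kappa(M)=\frac1{2\pi\sqrt{\det M}},
\end{equation}
locally uniformly in $M$. In this notation, equation \eqref{eq:MA} reads
\begin{equation}\label{eq:self}
\kappa\big(-\sqrt t\,D^2\Phi(p)\big)=\Phi(p)/\sqrt t .
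\end{equation}

\subsection{Upper bound}

Partition $D$ into windows of side $r/n$, and let $\langle\nabla h\rangle$ be the average of $\nabla h$ on each window. We add to $\cX$ a small reward, which will give Theorem~\ref{thm:shape}(c).

\begin{prop}\label{prop:upper}
Let $g\in\cA$, $r\ge1$ and $\theta,\eps_0>0$. For all small enough $\delta>0$,
\[
\limsup_{n\to\infty}\ \E\sup_{h\in\cA_n,\ \|h-g\|_\infty\le\delta}\Big[\cX(h)+\theta\int_D\Phi(\langle\nabla h\rangle)\Big]\le\sqrt{1+\theta^2}\,I(g)+\eps_0 .
\]
\end{prop}

\begin{proof}
We add a curl to $\cE$, one shell at a time, so as to make it as small as possible in the appropriate sense.

\emph{Step 1: a dual function.} For $0<\eps<1$, $t>0$ and $F\in\R^2$, let
\[
\Psi_t(F)=\max_{p\in\Delta}\Big\{F\cdot p+\sqrt t\,\Phi(p)-\frac\eps2|p|^2\Big\}.
\]
By Lemma~\ref{lem:slope} the maximum is attained at a unique interior point $p$. So $\Psi$ is smooth, and
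\[
D^2\Psi_t=\big(-\sqrt t\,D^2\Phi(p)+\eps\,\Id\big)^{-1},\qquad \partial_t\Psi_t=\frac{\Phi(p)}{2\sqrt t}.
\]
By \eqref{eq:self},
\begin{equation}\label{eq:super}
0<D^2\Psi_t\le\eps^{-1}\Id,\qquad \partial_t\Psi_t\ge\frac1{4\pi}\sqrt{\det D^2\Psi_t}\,.
\end{equation}

Let $t_0=1+\theta^2$. By convex duality, $\sqrt{t_0}\,\Phi(p)$ is the infimum over $F$ of $\max_{p'\in\Delta}\{F\cdot p'+\sqrt{t_0}\,\Phi(p')\}-F\cdot p$. By Dini's theorem, a bounded set of $F$'s approximates this infimum uniformly in $p\in\Delta$. Choose $F$ measurably as a function of $\nabla g$, and then approximate it in $L^1$. We obtain $F_0\in C_c^\infty(\inter D;\R^2)$ such that, for every $\eps$,
\begin{equation}\label{eq:F0}
\int_D\big(\Psi_{t_0}(F_0)-F_0\cdot\nabla g\big)\le\sqrt{t_0}\,I(g)+\eps_0/3 .
\end{equation}
After an integration by parts, $|\int F_0\cdot\nabla(h-g)|\le\eps_0/3$ whenever $\|h-g\|_\infty\le\delta$ and $\delta$ is small.

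\emph{Step 2: the martingale.} Let $t_j=t_0-j/K$, so that $t_K=\theta^2$. Take a smooth compactly supported cutoff $0\le\chi\le1$, equal to $1$ on a large disc $\{|F|\le\rho\}$. Define
\[
M_j(F)=\big(\chi(F)D^2\Psi_{t_{j-1}}(F)+\eps^3\Id\big)^{-1},
\]
\[
Y_0=F_0,\qquad Y_j=Y_{j-1}+M_j(Y_{j-1})\,\nabla u_j\big(x;M_j(Y_{j-1})\big).
\]
The eigenvalues of $M_j$ are bounded above and below in terms of $\eps$ alone. So the increments have conditional variance at most $C_\eps/K$, and $\E|Y_j|^2\le C_\eps$, with constants independent of $\rho$ and $K$.

For $|F|\le\rho$ we have $D^2\Psi_{t_{j-1}}\le M_j^{-1}$ and $\det M_j^{-1}\le\det D^2\Psi_{t_{j-1}}+4\eps^2$. Hence $\kappa(M_j)/2\le\partial_t\Psi_{t_{j-1}}+\eps$ by \eqref{eq:super}. On the event $|Y_{j-1}|\le\rho$, Taylor's formula and \eqref{eq:kappa} therefore give
\[
\E\big[\Psi_{t_j}(Y_j)-\Psi_{t_{j-1}}(Y_{j-1})\,\big|\,Y_{j-1}\big]\le\frac1K\Big(-\partial_t\Psi_{t_{j-1}}+\frac{\kappa(M_j)}2+o(1)\Big)\le\frac{\eps+o(1)}K .
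\]
The remainder is $o(1/K)$ because the Hessian of $\Psi$ is bounded and locally uniformly continuous. The complementary event has probability at most $C_\eps/\rho^2$. On it, the left side is at most $C_\eps/K$, by \eqref{eq:super}. Summing over $j$, we find, uniformly in $x$,
\begin{equation}\label{eq:dualvalue}
\E\,\Psi_{\theta^2}(Y_K(x))\le\Psi_{t_0}(F_0(x))+\eps+C_\eps\rho^{-2}+o(1).
\end{equation}

\emph{Step 3: conclusion.} Let $\psi=\sum_jw_j(x;M_j(Y_{j-1}(x)))$. By Lemma~\ref{lem:chain}, $\cE+\nabla^\perp\psi$ differs from $Y_K-F_0$ by a term which tends to $0$ in $L^2$. A curl is orthogonal to gradients, so
\[
\cX(h)=\int_D(Y_K-F_0)\cdot\nabla(h-h_n^-)+o(1),
\]
uniformly in $h$ and in expectation. The term containing $h_n^-$ does not depend on $h$ and has mean zero.

By the Poincar\'e inequality on each window and Lemma~\ref{lem:chain}, replacing $\int Y_K\cdot\nabla h$ by $\int Y_K\cdot\langle\nabla h\rangle$ costs $O(r/\sqrt{\log n})$. Moreover $\langle\nabla h\rangle\in\Delta$, so pointwise
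\[
Y_K\cdot\langle\nabla h\rangle+\theta\,\Phi(\langle\nabla h\rangle)\le\Psi_{\theta^2}(Y_K)+\eps .
\]
Now combine \eqref{eq:dualvalue} and \eqref{eq:F0}. Choose $\eps$ small, then $\rho$ large, then $K$ large.
\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
For every $g\in\cA$, we have $\displaystyle\liminf_{n\to\infty}\E\sup_{h\in\cA_n}\cX(h)\ge I(g)$.
\end{prop}

\begin{proof}
Fix a small $\eps>0$ and let $\Delta^\eps=\{\Phi\ge\eps\}$. Take a smooth cutoff $0\le\chi\le1$, supported in $\inter\Delta$ and equal to $1$ on $\Delta^\eps$. Let $\Delta_0\subset\inter\Delta$ be the convex hull of its support.

\emph{Step 1: perturbing a plane.} Let $p\in\Delta^\eps$, $t_j=1+\eps^2-j/K$ and $M_j(y)=-\sqrt{t_{j-1}}\,D^2\Phi(y)$. Starting from $Y_0=p$, define
\[
Y_j=Y_{j-1}+\chi(Y_{j-1})\nabla u_j\big(x;M_j(Y_{j-1})\big),\qquad \varphi=\sum_j\chi(Y_{j-1})\,u_j\big(x;M_j(Y_{j-1})\big).
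\]
These fields are stationary in $x$. By Lemma~\ref{lem:chain}, both $\varphi$ and $p+\nabla\varphi-Y_K$ tend to $0$ in $L^2$.

The martingale moves only from points of $\Delta_0$. So $\dist(Y_K,\Delta_0)$ is at most its largest increment, whose fourth moment is $O(1/K)$. Hence
\begin{equation}\label{eq:excess}
f:=\dist(p+\nabla\varphi,\Delta_0)\quad\text{satisfies}\quad \E f^2=o(1).
\end{equation}

Let $\tilde\Phi$ be $\Phi$ times a second cutoff supported in $\inter\Delta$ and equal to $1$ near $\Delta_0$. Write $\chi_j=\chi(Y_{j-1})$ and $\kappa_j=\tilde\Phi(Y_{j-1})/\sqrt{t_{j-1}}$. By orthogonality of martingale increments, \eqref{eq:kappa} and \eqref{eq:self},
\[
\E[\cE\cdot\nabla\varphi]=\frac1K\sum_j\E[\chi_j\kappa_j]+o(1).
\]
Taylor's formula gives in the same way
\[
\sqrt{t_0}\,\Phi(p)-\sqrt{t_K}\,\E\tilde\Phi(Y_K)=\frac1K\sum_j\E\Big[\frac{1+\chi_j^2}2\,\kappa_j\Big]+o(1).
\]
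The two summands differ by $(1-\chi_j)^2\kappa_j/2\le\eps/(2\sqrt{t_{j-1}})$, and $\sqrt{t_K}=\eps$. Therefore
\begin{equation}\label{eq:gain}
\E[\cE\cdot\nabla\varphi]\ge\Phi(p)-C\eps-o(1).
\end{equation}

\emph{Step 2: restoring the slope constraint.} We use Lipschitz truncation, as in \cite{AF}. Let $\mathcal Mf$ be the Hardy--Littlewood maximal function of $f$. We claim that $x\mapsto p\cdot x+\varphi(x)$ satisfies \eqref{eq:lip} on the set $\{\mathcal Mf\le c_0\}$, for some $c_0>0$ depending only on $\Delta_0$.

Let $d_0=\dist(\Delta_0,\partial\Delta)$. The support function $R_0$ of $\Delta_0$ satisfies $R_0(u)\le R(u)-d_0|u|$. Join $x'$ to $x$ by two segments through a point $w$, chosen uniformly in the disc of radius $d_0|x-x'|/4$ about their midpoint. Along this broken line, the increment of the function is at most
\[
R_0(w-x')+R_0(x-w)+\int f\le R(x-x')-\frac{d_0}2|x-x'|+\int f .
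\]
The average of $\int f$ over $w$ is at most $C(d_0)\,|x-x'|\,(\mathcal Mf(x)+\mathcal Mf(x'))$. This proves the claim. By \eqref{eq:excess} and the maximal inequality, $\mathcal Mf(x)>c_0$ has probability $o(1)$.

\emph{Step 3: gluing.} Let $d=\dist(\Delta^\eps,\partial\Delta)$. By the theorems of Rademacher, Lebesgue and Vitali, we can find finitely many disjoint closed squares $Q_i\subset\inter D$, with half-sides $r_i$, and affine functions $L_i$ with slopes $p_i\in\Delta^\eps$, such that
\[
\sum_i|Q_i|\,\Phi(p_i)\ge I(g)-C\eps,\qquad |g-L_i|\le d\eps r_i/4\ \text{ on }Q_i .
\]
Take $g_n\in\cA_n$ converging uniformly to $g$, and let $\varphi_i,f_i$ be the fields of Step 1 for $p_i$. Let $G_i$ be the set of points of the concentric square $(1-\eps)Q_i$ at which $\mathcal Mf_i\le c_0$ and $|\varphi_i|\le d\eps r_i/4$.

For large $n$, the function equal to $L_i+\varphi_i$ on $G_i$ and to $g_n$ on $\partial Q_i$ satisfies \eqref{eq:lip}. For two points of $G_i$ this is Step 2. A point of $G_i$ and a point of $\partial Q_i$ are at distance at least $\eps r_i$, and $R(u)\ge p_i\cdot u+d|u|$, which absorbs the three errors of size $d\eps r_i/4$. Extend this function to $Q_i$, and use $g_n$ outside the squares. This defines $h\in\cA_n$.

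Since $\cE$ is centered, $\E\cX(h)=\sum_i\E\int_{Q_i}\cE\cdot\nabla h$. Almost everywhere on $G_i$ we have $\nabla h=p_i+\nabla\varphi_i$. Elsewhere in $Q_i$ the two differ by at most $2+f_i$, and $\E|Q_i\setminus G_i|\le(2\eps+o(1))|Q_i|$. By \eqref{eq:gain}, \eqref{eq:excess} and Cauchy--Schwarz,
\[
\E\cX(h)\ge I(g)-C\sqrt\eps-o(1). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shape}(b) and (c)}

The assertions about the maximizer are Proposition~\ref{prop:var}. Write $I_*=I(h_\infty)$ and assume $s_n\to\infty$. The suprema in Propositions~\ref{prop:upper} and~\ref{prop:lower} are Lipschitz functions of $\xi$, with constant $O(1/\sqrt{\log n})$. By Gaussian concentration, both bounds hold in probability.

By Lemma~\ref{lem:white}, the logarithm of the weight \eqref{eq:weight} is
\[
s_nn^2\,W_n(h_n-h_n^-)+O\big((1+\lambda_n)n^2\big)=s_nn^2\big(\cX(h_n)+o(1)\big)
\]
in probability, uniformly over configurations.

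Let $h\in\cA_n$, and let $U$ be uniform in $[0,1[$. Then $\lfloor nh(v/n)+U\rfloor$ is the height function of a configuration, and its mean is $nh(v/n)$. So the maximum of the linear form $W_n$ over $\cA_n-h_n^-$ is attained by a configuration. By Proposition~\ref{prop:lower}, some configuration has log-weight at least $s_nn^2(I_*-o(1))$. There are only $e^{O(n^2)}$ configurations. Hence, for every $\theta\in\,]0,1[$, whp the random configuration satisfies
\begin{equation}\label{eq:nearopt}
\cX(h_n)\ge I_*-\theta^2 .
\end{equation}

Cover $\cA$ by finitely many open balls of radius at most $\theta$, as in Proposition~\ref{prop:upper} with $\eps_0=\theta^2$. They cover $\cA_n$ for large $n$. Whp, every $h\in\cA_n$ in the ball with center $g$ satisfies
\begin{equation}\label{eq:ball}
\cX(h)+\theta\int_D\Phi(\langle\nabla h\rangle)\le I(g)+C\theta^2 .
\end{equation}
In particular $\sup\cX\le I_*+C\theta^2$, which gives the limit of $\log Z_n/(s_nn^2)$.

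Combining \eqref{eq:nearopt} and \eqref{eq:ball}, whp $h_n$ lies within $\theta$ of some $g$ with $I(g)\ge I_*-C\theta^2$, and
\[
\int_D\Phi(\langle\nabla h_n\rangle)\le C\theta .
\]
As $\theta\to0$, such functions $g$ converge to $h_\infty$, by compactness, semicontinuity and uniqueness. This proves (b). On a window containing all three types, $\langle\nabla h_n\rangle$ belongs to a finite subset of $\inter\Delta$, so $\Phi(\langle\nabla h_n\rangle)\ge c_r>0$. This proves (c). \qed

\section{Persistence of the arctic curve}\label{sec:persist}

In this section $\lambda_n(\log n)^{3/4}\to0$. The limit shape says nothing about a single path, and a layer of $o(n)$ paths could a priori drift into the empty region. We exclude this by exchanging the outermost path with a free trajectory. Integer parts are omitted from the notation.

\subsection{Walks and geodesics}

Use the time $\tau=y-x$ and the position $z=x+y$. Extend each path by a vertical half-line below its starting point and a horizontal half-line to the left of its endpoint. Numbered from the outside, the paths become walks $z_1,z_2,\dots$ with steps $\pm1$ and $z_i-z_{i+1}\ge2$. On its half-lines, a walk satisfies $z_i(\tau)\le|\tau|$. Up to a constant, the pure weight is $\exp\big(\frac b{2n}\sum_{i,\tau}z_i(\tau)\big)$.

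In these coordinates $\Gamma$ is a $1$-Lipschitz function on $[-A,1]$, with $\Gamma(\tau)>|\tau|$ in the interior and equality at the ends. Let $k=\lceil\eta n\rceil$. Theorem~\ref{thm:shape}(a) has two consequences. For all $\eta,\eps>0$, whp
\begin{equation}\label{eq:below}
z_k(n\tau)\le n(\Gamma(\tau)+\eps)\quad\text{for all }\tau\in[-A,1].
\end{equation}
For $\tau\in\,]-A,1[$, $\eps>0$ and all small enough $\eta$, whp
\begin{equation}\label{eq:above}
z_k(n\tau)\ge n(\Gamma(\tau)-\eps).
\end{equation}

A \emph{geodesic} is a function $\gamma$ with $\gamma'(\tau)=\tanh(c-b\tau/2)$ for some $c\in\R$. These are the free trajectories of \cite{DFG}. To $\gamma$ we associate a random walk $\ell$ with independent steps. Its step at time $\tau$ equals $\pm1$ with probability proportional to $\exp\big(\pm(c-b\tau/(2n))\big)$. Its mean follows a translate of $n\gamma(\cdot/n)$ up to $O(1)$. By summation by parts, a trajectory with given endpoints has probability proportional to $\exp\big(\frac b{2n}\sum_\tau\ell(\tau)\big)$, exactly as a path of the pure model.

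\subsection{Exchanging a path with a free trajectory}

\begin{lemma}\label{lem:exchange}
Let $\gamma$ be a geodesic, $T$ a compact interval, $\tau_0\in T$ and $\eps>0$. For all small enough $\eta>0$, the following hold.

{\rm(A)} Suppose that $T=[-A,1]$ and $\gamma\ge\Gamma+2\eps$ on $T$. Then with probability tending to $0$,
\[
z_k(n\tau)\le n(\gamma(\tau)-\eps)\ \text{ for all }\tau\in T\quad\text{and}\quad z_1(n\tau_0)\ge n(\gamma(\tau_0)+4\eps).
\]

{\rm(B)} Suppose that $T\subset\,]-A,1[$. Then with probability tending to $0$,
\[
z_k(n\tau)\ge n(\gamma(\tau)+\eps)\ \text{ at both ends of }T\quad\text{and}\quad z_k(n\tau_0)\le n(\gamma(\tau_0)-4\eps).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:LS}, we may fix the disorder and assume that
\begin{equation}\label{eq:small}
\lambda_n|\omega(V)|\le\delta_n|\partial V|\quad\text{for all }V,\qquad\text{with }\delta_n\to0 .
\end{equation}
We first prove (A). Let $\mathcal B$ be the event in question. Take an independent walk $\ell=\ell^0+2j$ on $nT$. Here $\ell^0$ is the walk associated with $\gamma$, started within $O(1)$ of $n\gamma$ with the parity of the $z_i$, and $j$ is uniform among the integers of $[0,\eps n/2]$. Define
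\[
r_\tau=\#\{i\le k:\ z_i(\tau)+2(i-1)>\ell(\tau)\}.
\]
The indices counted here form an initial segment.

\emph{Good pairs.} With probability at least $1/2$, the walk $\ell^0$ stays within $\eps n/2$ of $n\gamma$. Each difference $z_i-\ell^0$ is even and changes by at most $2$ per step. So a given index $i$ and a given time step contribute to $|r_{\tau+1}-r_\tau|$ for at most one value of $j$. For at least half of the values of $j$, it follows that
\begin{equation}\label{eq:TV}
\sum_\tau|r_{\tau+1}-r_\tau|\le C\eta n/\eps .
\end{equation}
Call a pair $(z,\ell)$ \emph{good} if $z\in\mathcal B$ and both properties hold. Good pairs have total probability at least ${\rm Prob}(\mathcal B)/4$.

\emph{The exchange.} For a good pair, $z_1<\ell$ at both ends of $nT$ and $z_1>\ell$ at $n\tau_0$. Let $[\tau_1,\tau_2]$ be the excursion of $z_1$ above $\ell$ which contains $n\tau_0$. On this interval put
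\begin{equation}\label{eq:swap}
\ell'=z_1,\qquad z_i'=\max\big(z_{i+1},\ \min(z_i,\ \ell-2(i-1))\big)\quad(1\le i\le k),
\end{equation}
where $z_{k+1}$ is read as $-\infty$. Change nothing else.

Nothing moves at $\tau_1$ and $\tau_2$. Maxima and minima of walks of equal parity are walks. Each of the three arguments in \eqref{eq:swap} decreases by at least $2$ with $i$, so $z_i'-z_{i+1}'\ge2$. For small $\eta$, the walk $\ell-2k$ lies above $z_k$ and above $|\tau|$. Hence $z_k$ and all the half-lines are unchanged, and $z'$ is a valid configuration. Explicitly, for $\tau_1<\tau<\tau_2$ and $r=r_\tau\ge1$,
\begin{equation}\label{eq:explicit}
z_i'=z_{i+1}\ \ (i<r),\qquad z_r'=\ell-2(r-1),\qquad z_i'=z_i\ \ (i>r).
\end{equation}
At each time we have thus removed the outermost particle and inserted another one.

\emph{Change of weight.} By \eqref{eq:explicit}, the sum $\ell+\sum_iz_i$ changes by $2(r_\tau-1)\le2k$ in absolute value at each time. So the product of the pure weight and the probability of $\ell$ changes by a factor $e^{O(\eta n)}$.

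The height changes by $1$ on the set $V$ of squares lying between $z'_{r_\tau}(\tau)$ and $z_1(\tau)$, and is unchanged elsewhere. By \eqref{eq:TV}, $|\partial V|\le Cn$ when $\eta\le\eps$. By \eqref{eq:small}, the disorder contributes a factor $e^{o(n)}$.

\emph{Multiplicity.} By \eqref{eq:explicit}, the pair $(z,\ell)$ is determined by $(z',\ell')$, the times $\tau_1,\tau_2$ and the sequence $(r_\tau)$ between them. There are at most $e^{\alpha(\eta)n}$ choices of these data compatible with \eqref{eq:TV}, where $\alpha(\eta)\to0$ as $\eta\to0$.

\emph{Conclusion.} Every image pair has $\ell'(n\tau_0)\ge n(\gamma(\tau_0)+4\eps)$. By Hoeffding's inequality, this event has probability at most $e^{-cn}$, with $c>0$ independent of $\eta$. Therefore
\[
{\rm Prob}(\mathcal B)\le4\exp\big((\alpha(\eta)+C\eta+o(1)-c)\,n\big),
\]
which proves (A).

For (B), apply the same construction to the walks $-z_k>\dots>-z_1$ and to $-\gamma$, with $b$ replaced by $-b$. Only the validity of the new configuration needs a different justification. The exchange now moves the $k$ outermost paths away from all the others, so it creates no intersection. For small $\eta$, none of them is on a half-line during $nT$, since $\mu<1$ on $[0,A[$. Their endpoints are therefore preserved. The estimates on weight and multiplicity are unchanged.
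\end{proof}

\subsection{Proof of Theorem~\ref{thm:arctic}(a)}

We first show that \emph{a geodesic lying weakly below $\Gamma$ at two times lies weakly below $\Gamma$ in between}. Suppose not. After moving the two times slightly inwards and lowering the geodesic, we find $T\subset\,]-A,1[$, $\tau_0\in T$ and $\eps>0$ such that $\gamma\le\Gamma-2\eps$ at the ends of $T$ and $\gamma(\tau_0)\ge\Gamma(\tau_0)+5\eps$. By \eqref{eq:below} and \eqref{eq:above}, the event in Lemma~\ref{lem:exchange}(B) then holds whp for small $\eta$. This is a contradiction.

Now fix $\tau_0\in\,]-A,1[$ and $\eps>0$. Let $\gamma_c$ be the geodesic with parameter $c$ and $\gamma_c(\tau_0)=\Gamma(\tau_0)+\eps$. Let $C_+$ be the set of $c$ for which $\gamma_c\le\Gamma$ somewhere on $[\tau_0,1]$, and define $C_-$ in the same way with $[-A,\tau_0]$. These sets are closed, and they are disjoint by the previous paragraph. As $\Gamma$ is $1$-Lipschitz, $C_+$ omits all large positive $c$ and $C_-$ omits all large negative $c$. Since $\R$ is connected, some $c$ belongs to neither. For this $c$ we have $\gamma_c>\Gamma$ on all of $[-A,1]$.

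Apply Lemma~\ref{lem:exchange}(A) to $\gamma_c+2\eps$, and use \eqref{eq:below}. Whp, $z_1(n\tau_0)\le n(\Gamma(\tau_0)+7\eps)$. The matching lower bound follows from \eqref{eq:above}, since $z_1\ge z_k$. All the functions involved are $1$-Lipschitz, so the convergence is uniform. \qed

\section{Disappearance of the frozen regions}\label{sec:melt}

We now assume $\lambda_n(\log n)^{3/4}\to\infty$. A new path crossing an empty region can gain $\lambda_nn(\log n)^{3/4}$ from the disorder. We show that the rest of the configuration can make room for it at a much smaller cost.

\subsection{The gain of a single path}

The next lemma is a version, for directed paths, of the lower bound in \cite{LS,DW}. The construction by triangles, each tested on a smaller core, follows \cite{DW}.

\begin{lemma}\label{lem:path}
There is $c>0$ such that, with probability tending to $1$ as $m\to\infty$, some $1$-Lipschitz function $f\ge0$ supported in $[-m,m]$ satisfies
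\[
\omega\big(\{(x,y):\ 0<x+y\le f(x-y)\}\big)\ge c\,m(\log m)^{3/4}.
\]
\end{lemma}

\begin{proof}
The maximum over $f$ has variance $O(m^2)$, by the Efron--Stein inequality. So it suffices to bound its mean. Let $K=\lfloor(\log m)/5\rfloor$ and $\theta=1/(4\sqrt K)$, and start from $f=0$.

At stage $j=0,\dots,K-1$, divide $[-m,m]$ into intervals of length $L=2m\,8^{-j}$. The current $f$ is affine on each of them. Call an interval \emph{active} if $|f'|\le1/2$ on it. The \emph{core} of an active interval is the set of sites with $x-y$ in its middle half and
\[
\theta L/8<x+y-f(x-y)\le\theta L/4 .
\]
It contains at least $c\theta L^2$ sites. If the sum of $\omega$ over the core is positive, add to $f$ the tent function with slopes $\pm\theta$ on this interval. Then $f$ remains $1$-Lipschitz. The derivatives of the tents are orthogonal, so $\int f'^2\le2mK\theta^2$. Hence active intervals always cover at least three quarters of $[-m,m]$.

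All possible later tents together raise $f$ by at most $\theta L/14$. So an accepted core lies under the final curve, a rejected core lies above it, and neither meets a later core. Each core is thus examined with fresh independent variables, and the sites never examined contribute $0$ in expectation. The positive part of a sum of $N$ of the $\omega_v$ has mean at least $c\sqrt N$. The expected total is therefore at least $cKm\sqrt\theta\ge c'm(\log m)^{3/4}$.
\end{proof}

\subsection{Level loops}

We use the standard swapping of two height functions along a level line \cite{She}. Let $H$ and $G$ be the height functions of two configurations. On the vertices of any triangle, $G-H$ is constant or takes two consecutive values. So its level lines at half-integer levels are disjoint simple loops of the dual honeycomb lattice, of total length $O(n^2)$.

Let $V$ be the set of sites inside one loop. Choose the sign $+$ if $G-H$ is larger just inside the loop than just outside, and the sign $-$ otherwise. Then $H\pm1_V$ is again the height function of a configuration. Indeed, up to an additive constant it equals $G$ on each triangle crossed by the loop, and $H$ on every other triangle.

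Let $J$ be the flow of Lemma~\ref{lem:flow} for $\omega$. Then $|\omega(V)|$ is at most the sum of $|J_e|$ over the edges crossed by the loop. Each edge is crossed by at most one loop, so
\begin{equation}\label{eq:loops}
\sum_{\rm loops}|\omega(V)|\le\sum_e|J_e| .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:arctic}(b)}

Fix a point of $U$. Since $h^-<h^+$ there, we can choose constants $c_n$ so that the deterministic configuration
\[
G=\med\big(nh_n^-(\cdot/n),\ \lfloor c_n+(x+y)/3\rfloor,\ nh_n^+(\cdot/n)\big)
\]
equals its middle argument on a square $B\subset nU$ whose side is proportional to $n$.

We bound the probability that $\nabla H$ is constant on $B$. The lattice automorphism $(x,y)\mapsto(-y,x-y)$, acting on $H-(x+y)/3$, permutes the three frozen phases. It preserves the law of the disorder and the form of $G$ on $B$. After shrinking $B$, it therefore suffices to treat the event $\mathcal F$ that $H$ is constant on $B$. Translate coordinates so that $B=[-2m,2m]^2$, with $m$ proportional to $n$.

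For an integer $|k|\le m$, let $f_k$ be the function equal to $0$ on $[-m,m]$, equal to $k$ outside $[-2m,2m]$, and affine in between. Write $U(F)=\{(x,y)\in B:\ x+y>F(x-y)\}$. Whp the disorder has the following three properties:
\begin{itemize}
\item[(i)] $\sum_e|J_e|\le n^2(\log n)^{2/3}$;
\item[(ii)] $|\omega(U(f_k))-\omega(U(k))|\le n(\log n)^{2/3}$ for all $|k|\le m$;
\item[(iii)] there is a function $f$ as in Lemma~\ref{lem:path}, for the field $-\omega$.
\end{itemize}
Here (i) follows from Lemma~\ref{lem:flow}, and (ii) from the sub-Gaussian tail and a union bound. Fix such a disorder and such an $f$.

Let $H\in\mathcal F$. Inside $B$, the level lines of $G-H$ are the staircases between $x+y=k$ and $x+y=k+1$, for $k$ in one residue class modulo $3$. They have distinct levels, so they belong to distinct loops, and each of these loops meets $B$ only along its staircase. At least $cn$ of them have $|k|\le m$. By (i) and \eqref{eq:loops}, one of these has length at most $Cn$ and satisfies
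\[
|\omega(V)|\le Cn(\log n)^{2/3}.
\]
Swap along this loop. The new configuration $H_1=H\pm1_V$ equals a constant plus $1_{U(k)}$ on $B$. In other words, exactly one path now crosses $B$.

We reroute this path, replacing $U(k)$ by $U(f_k+f)$. The function $f_k+f$ is $1$-Lipschitz, and the two sets agree near $\partial B$. So the result $H_2$ is a valid configuration. By (ii) and (iii),
\[
\sum_v\omega_v\,(H_2-H)(v)\ge cn(\log n)^{3/4}-Cn(\log n)^{2/3}.
\]
Since $|H_2-H|\le2$, the pure weight changes by a factor $e^{O(n)}$. The configuration $H$ can be recovered from $H_2$, the loop, the sign and $k$, and there are $e^{O(n)}$ choices of these. Consequently
\[
{\rm Prob}(\mathcal F\mid\omega)\le\exp\big(Cn-c'\lambda_nn(\log n)^{3/4}\big)\longrightarrow0 .
\]
This proves the first assertion.

Since $A>1$ and $\mu(A-1)>0$, formula \eqref{eq:hpm} shows that $D^\circ$ contains all points of $]0,A[\,\times\,]0,1[$ close to the corner $(A,1)$. So whp some path passes within $\eps n$ of this corner, and then so does the outermost path. This path is monotone, and the second assertion follows. \qed

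\section{Conclusion and discussion}\label{sec:conclusion}

In the pure model, the boundary of the empty facet and the trajectory of the outermost path are the same curve. With random face weights they respond to different quantities. The limit shape feels the energy that a whole surface can collect, which is of order $\lambda_n(\log n)^{1/2}$ per unit area. The outermost path feels the energy that one curve can collect, which is of order $\lambda_n(\log n)^{3/4}$ per unit length. This is why the outermost path is the first to leave.

Note that Section~\ref{sec:persist} uses the disorder only through \eqref{eq:small}, which also implies the convergence of $h_n$ to $h_0$. The conclusion of Theorem~\ref{thm:arctic}(a) therefore holds for every deterministic perturbation satisfying \eqref{eq:small}. This includes any perturbation of the edge weights by factors tending uniformly to $1$, however irregular.

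We have not treated the two critical windows, where $\lambda_n(\log n)^{3/4}$ or $\lambda_n(\log n)^{1/2}$ has a finite positive limit. In the first, we expect the outermost path to follow a curve between $\Gamma$ and the corner. In the second, we expect the surface tension to follow a Monge--Amp\`ere flow of the type in \cite{AGGT}, started from the lozenge entropy. We also expect that a typical window at strong disorder contains a single type of lozenge, whereas Theorem~\ref{thm:shape}(c) proves only that it contains at most two. Finally, we do not know a closed formula for $\Phi$, or for $h_\infty$ even in the hexagon.

\end{document}
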